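\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\db}{\bar\partial}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\lodd}{\lambda_1^{\mathrm{odd}}}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\RE}{Re}

\begin{document}
\title{Which metrics maximize the first eigenvalue on a surface of genus two?}
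\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a surface of genus two the product of the first eigenvalue of the Laplacian and the area is at most $16\pi$. Nayatani and Shoda proved that equality holds on the Bolza surface and on a one-parameter family through it. We determine all cases of equality: they are the double covers of the round sphere for which an explicit $4\times4$ matrix has norm at most one. The maximal metrics include a cover branched over a triangular prism, any two marked Bolza metrics can be joined through maximal metrics, and in some conformal classes every maximal metric breaks the symmetry. The criterion comes from an exact formula, in terms of the Schiffer kernel, for the index and nullity of any meromorphic function on any compact Riemann surface.
\end{abstract}

\section{Introduction and main results}
\subsection{Upper bounds on the first eigenvalue}\label{sec:bounds}
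Let $M$ be a closed oriented surface of genus $\gamma$. By a metric we mean $g=\rho g_*$, where $g_*$ is a smooth metric and $\rho\in L^p$, $p>1$, is positive almost everywhere. In particular, conical singularities are allowed. The first eigenvalue $\lambda_1(g)$ is the infimum of the Rayleigh quotient over functions in $H^1(M,g_*)$ with zero $g$-mean. If $\Pi:M\to\SSS^2$ is a conformal branched covering of degree $d$, the inequality of Yang and Yau \cite{YY} states that
\begin{equation}\label{YY}
\lambda_1(g)\area(g)\le 8\pi d.
\end{equation}
For $\gamma=2$ one can take $d=2$, and so
\begin{equation}\label{16pi}
\lambda_1(g)\area(g)\le 16\pi.
\end{equation}
We call $g$ \emph{maximal} if it gives equality in \eqref{16pi}. Which metrics are maximal?

On the sphere and on the torus the best metric is unique up to isometry and scaling \cite{H,Nad}. Jakobson, Levitin, Nadirashvili, Nigam and Polterovich \cite{JLNNP} conjectured that the double cover of the round sphere branched over a regular octahedron, which is conformally the Bolza surface, is maximal. They deduced this from a bound for a mixed Dirichlet--Neumann problem, which they checked numerically. Nayatani and Shoda \cite{NS} proved the conjecture. More precisely, they showed that the cover $w^2=z(z^4+2\cos2\theta\, z^2+1)$, $0<\theta<\pi/2$, is maximal exactly when $\theta_1\le\theta\le\pi/2-\theta_1$, where $\theta_1\approx0.65$. By continuity, their results also apply to small perturbations of the interior members of this family. As far as we know, no other maximal metrics have been found; see the account in \cite[Section 1]{Ros}. For $\gamma>2$ the analogue of \eqref{16pi} is strict \cite{K}.

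The arguments of \cite{JLNNP,NS} depend on reflection symmetries. In this paper we treat all metrics, with no symmetry assumption.

\subsection{Double covers of the sphere}\label{sec:covers}
Identify $\SSS^2$ with $\C\cup\{\infty\}$ by stereographic projection. Let $f$ be a polynomial of degree five or six with simple roots. Denote by $M_f$ the Riemann surface $w^2=f(z)$, and by $g_f$ the pullback to $M_f$ of the round metric $4|dz|^2/(1+|z|^2)^2$. We attach two $4\times4$ matrices to $f$.

Let $p_0,p_1$ be a basis of the polynomials of degree at most one which is orthonormal for the squared norm $\frac1\pi\int_\C|p|^2|f|^{-1}dx\,dy$. The positive definite Hermitian matrix $A$ is defined by
\begin{equation}\label{defA}
\sum_{j,k=0}^3A_{jk}z^j\bar\zeta^k=(1+z\bar\zeta)^2\Big(p_0(z)\overline{p_0(\zeta)}+p_1(z)\overline{p_1(\zeta)}\Big).
\end{equation}
Next, let $F(z,\zeta)=\sum_{j,k=0}^3F_{jk}z^j\zeta^k$ be the symmetric polynomial such that
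\begin{equation}\label{defF}
F(z,z)=f(z),\qquad
\pv\int_\C\frac{F(z,\zeta)\,\bar z^k}{(z-\zeta)^2|f(z)|}\,dx\,dy=0\quad(k=0,1)
\end{equation}
whenever $f(\zeta)\neq0$. The first condition determines $F$ up to $(z-\zeta)^2$ times a polynomial of degree at most one in each variable. The second is then a linear system for that polynomial, and its matrix is the Gram matrix of $1,z$. Thus $F$ is unique; its existence is shown in Section \ref{sec:evenodd}. Put
\begin{equation}\label{defsigma}
\sigma(f)=\max_{\ell\in\C^4\setminus\{0\}}\frac{\big|\sum F_{jk}\ell_j\ell_k\big|}{\sum A_{jk}\ell_j\bar\ell_k}.
\end{equation}
This is the largest of the four singular values of the matrix $A^{-1/2}F\bar A^{-1/2}$.

\subsection{Main results}
Our main result is
\begin{theorem}\label{thm:main}
A metric on a surface of genus two is maximal if and only if it is isometric to a constant multiple of $g_f$ for some $f$ with $\sigma(f)\le1$.

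Moreover, for every $f$ the number of eigenvalues of $g_f$ in $(0,2)$ is the number of singular values of $A^{-1/2}F\bar A^{-1/2}$ greater than one. The multiplicity of the eigenvalue $2$ is three plus the number of singular values equal to one.
\end{theorem}

For the Bolza metric the conjecture of \cite{JLNNP} becomes the inequality
\begin{equation}\label{bolza}
\sigma(z^5-z)=\frac{\Gamma(1/8)\,\Gamma(3/8)}{8\sqrt3\;\Gamma(5/8)\,\Gamma(7/8)}=0.8245\ldots<1.
\end{equation}

Let $\cC$ be the space of six-point subsets of $\SSS^2$, and let $\cM\subset\cC$ consist of the branch sets of the covers with $\sigma\le 1$. By Theorem \ref{thm:main}, the maximal metrics up to isometry and scaling are parametrized by $\cM/O(3)$. By the existence theorem of Petrides \cite{P}, the image of $\cM$ in moduli space is exactly the set of conformal classes on which the supremum of $\lambda_1\area$ is $16\pi$. The next theorem shows that $\cM$ is not merely a small neighbourhood of the octahedra.

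\begin{theorem}\label{thm:geom}\
\begin{itemize}
\item[\rm(i)] The set $\cM$ is compact.
\item[\rm(ii)] The interior of $\cM$ contains the set of roots of $z^6+cz^3+1$ if $|c|=10$, and also if $c$ is purely imaginary and $7\le|c|\le10$. These sets include a regular octahedron $(c=5\sqrt2\,i)$ and a triangular prism $(c=10)$.
\item[\rm(iii)] Let $\cM_0$ be the component of the interior of $\cM$ containing the regular octahedra. Then $\pi_1(\cM_0)$ maps onto the spherical braid group $\pi_1(\cC)$. Consequently, any two marked Bolza surfaces are joined by a path in Teichm\"uller space along which every conformal class contains a maximal metric.
\item[\rm(iv)] There are Riemann surfaces of genus two which carry maximal conformal metrics, none of them invariant under the group of holomorphic automorphisms.
\end{itemize}
\end{theorem}

Theorem \ref{thm:main} is a special case of a formula valid in every genus and degree. Let $M$ be a compact Riemann surface of genus $\gamma$, and let $z=\Pi$ be a meromorphic function of degree $d\ge1$ with polar divisor $D$. Let $g_\Pi$ be the pullback of the round metric. The \emph{index} $\Ind\Pi$ is the number of eigenvalues of $g_\Pi$ in $[0,2)$, and the \emph{nullity} $\Nul\Pi$ is the multiplicity of the eigenvalue $2$.

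Denote by $E$ the space of meromorphic $1$-forms with poles bounded by $2D$. By the Riemann--Roch theorem, $\dim_\C E=2d+\gamma-1$. Let $\omega_1,\dots,\omega_\gamma$ be an orthonormal basis of holomorphic $1$-forms for the squared norm $\frac i2\int\omega\wedge\bar\omega$. Let $S(P,P')$ be the Schiffer kernel of $M$, recalled in Section \ref{sec:schiffer}. It is holomorphic except for a double pole on the diagonal, so
\[
Z=\big(z(P)-z(P')\big)^2S(P,P')
\]
belongs to $E\otimes E$. For $\ell\in E^*$ set $Z(\ell)=(\ell\otimes\ell)Z$ and
\begin{gather*}
H(\ell)=\sum_{j=1}^\gamma\Big(|\ell(\omega_j)|^2+2|\ell(z\omega_j)|^2+|\ell(z^2\omega_j)|^2\Big),\\
q(\ell)=H(\ell)-\RE Z(\ell).
\end{gather*}
We regard $q$ as a quadratic form on the \emph{real} vector space $E^*$, with negative index $\ind q$ and nullity $\nul q$.

\begin{theorem}\label{thm:index}
$\Ind\Pi=\ind q$ and $\Nul\Pi=3+\nul q$.
\end{theorem}

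\begin{cor}\label{cor}
{\rm(a)} Equality holds in \eqref{YY} if and only if, after composing $\Pi$ with a M\"obius transformation, $g$ is a constant multiple of $g_\Pi$ and $\ind q=1$.

{\rm(b)} Every meromorphic function of degree $d\geq 1$ satisfies $\Ind\Pi\le2d+\gamma-1$.
\end{cor}

The Morse index of a complete oriented minimal surface of finite total curvature in $\R^3$ is the index of its Gauss map \cite{FC}. For $\gamma=0$, part (b) is due to Ejiri and Kotani \cite{EK} and to Montiel and Ros \cite{MR}. For $\gamma\ge1$ it improves the bound $4d+2\gamma-3$ of Ejiri and Micallef and the bound $3d+3\gamma-3$ of Nayatani; both are stated in \cite[Section 1]{EM}.

Several earlier ideas are close to ours. The papers \cite{EK,MR} describe the nullity by a period problem for branched minimal surfaces, and this is the tool used in \cite{NS}. Ejiri and Shoda \cite{ES} compute the index of triply periodic minimal surfaces from matrices of periods. Our starting point, Lemma \ref{lem:EM}, is the comparison formula of Ejiri and Micallef \cite{EM}, and the space $E$ occurs in their work as a space of obstructions. The new step is to eliminate the variables in the opposite order, which turns their estimate into an equality. The condition $\sigma\le1$ has the form of the Grunsky-type inequalities of Bergman and Schiffer \cite{BS}.

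Theorem \ref{thm:index} is proved in Section \ref{sec:index}, Theorem \ref{thm:main} and Theorem \ref{thm:geom}(i) in Section \ref{sec:main}, and the rest of Theorem \ref{thm:geom} in Section \ref{sec:prisms}. The only numerical inputs are a few values of the Gamma function.

\begin{remark}
Theorem \ref{thm:main} characterizes $\cM$ completely, but we have not determined its homotopy type. In particular, we do not know whether $\cM$ is connected.
\end{remark}

\section{The index of a meromorphic function}\label{sec:index}
\subsection{The Schiffer kernel}\label{sec:schiffer}
Let $t=x+iy$ be a local coordinate on $M$. For forms $\varphi=h\,dt$ and $\beta=b\,d\bar t$ we write
\[
\int\varphi\beta=\int hb\,dx\,dy,\qquad\|\varphi\|^2=\int|h|^2dx\,dy,\qquad\|\beta\|^2=\int|b|^2dx\,dy.
\]
The same notation is used for $\C^3$-valued forms. A dot denotes the complex \emph{bilinear} product on $\C^3$.

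Let $\mathcal G(P,P')$ be the Green function of a smooth conformal metric, with singularity $-\frac1{2\pi}\log|t-t'|$. The Schiffer kernel is $S=-4\,\partial_P\partial_{P'}\mathcal G$; see \cite{SS}, and \cite{Fay} for its expression through theta functions. It is symmetric and holomorphic off the diagonal. It does not depend on the metric, so it is invariant under automorphisms of $M$. Near the diagonal,
\[
S=\Big(\frac1{\pi(t-t')^2}+\text{holomorphic}\Big)\,dt\,dt'.
\]
Every smooth $(0,1)$-form has an orthogonal Hodge decomposition $\beta=\db Y+\bar\eta$ with $\eta$ holomorphic. Green's formula gives $Y(P)=4\int_{P'}(\partial_{P'}\mathcal G)\,\beta+\mathrm{const}$. Hence
\begin{equation}\label{beurling}
\partial Y(P)=-\pv\int_{P'}S(P,P')\beta(P').
\end{equation}
In particular,
\begin{equation}\label{Sorth}
\pv\int_{P'}S(P,P')\bar\omega(P')=0\quad\text{for every holomorphic }\omega.
\end{equation}

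\subsection{A null line bundle}
Let $N:M\to\SSS^2\subset\R^3$ be the map $\Pi$ written in Cartesian coordinates, and define
\[
N=\frac{(z+\bar z,\,-i(z-\bar z),\,|z|^2-1)}{1+|z|^2},\qquad
\nu=\frac{(1-z^2,\,i(1+z^2),\,2z)}{\sqrt2}.
\]
Direct calculation gives $\nu\cdot N=0$, $\db N=\sqrt2\,(1+|z|^2)^{-2}\nu\,d\bar z$, and
\begin{equation}\label{nunu}
\nu(P)\cdot\nu(P')=-\big(z(P)-z(P')\big)^2.
\end{equation}
The vector $\nu$, replaced by $\nu/z^2$ near the poles of $z$, spans a holomorphic line subbundle $\cL\cong\mathcal O(-2D)$ of $M\times\C^3$. The splitting $\C^3=\cL\oplus\bar\cL\oplus\C N$ is orthogonal, and $\db N$ takes values in $\cL$. Let $\pr$ be the orthogonal projection onto $\cL$.

The numbers $\Ind\Pi$ and $\Nul\Pi$ are the index and nullity of the conformally invariant form
\[
Q(u)=\int_M\big(|\nabla u|^2-|\nabla N|^2u^2\big)=4\big(\|\db u\|^2-\|u\,\db N\|^2\big).
\]
For a smooth conformal metric this is the form of a Schr\"odinger operator with smooth potential. It is therefore enough to consider smooth real functions $u$.

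\begin{lemma}[cf.\ \cite{EM}]\label{lem:EM}
For every smooth $X:M\to\R^3$,
\[
\|\db X\|^2-2\|\pr\db X\|^2=\tfrac14\,Q(X\cdot N).
\]
\end{lemma}
\begin{proof}
Write $X=uN+\xi+\bar\xi$, where $\xi$ is a section of $\cL$. Then $\db\xi$ takes values in $\cL$. Since $\nu\cdot\nu=0$ and $\xi\cdot N=0$, we have $\partial\xi=\pr\partial\xi-(\xi\cdot\partial N)N$. The three components of $\db X$ are therefore
\[
\db X=(u\,\db N+\db\xi)+\overline{\pr\partial\xi}+(\db u-\bar\xi\cdot\db N)N,
\]
and the left-hand side of the lemma equals
\[
\|\db u-\bar\xi\cdot\db N\|^2+\|\pr\partial\xi\|^2-\|u\,\db N+\db\xi\|^2.
\]
The terms quadratic in $\xi$ add up to $\|\partial\xi\|^2-\|\db\xi\|^2$, which vanishes by Stokes' theorem. The mixed terms add up to
\[
-2\RE\int(u\xi)_{\bar t}\cdot N_t\,dx\,dy=2\RE\int u\,\xi\cdot N_{t\bar t}\,dx\,dy=0,
\]
because $N_{t\bar t}$ is parallel to $N$. The remaining terms give $Q(u)/4$.
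\end{proof}

\subsection{Proof of Theorem \ref{thm:index}}
Consider pairs $(X,\beta)$, where $X:M\to\R^3$ is smooth and $\beta$ is a smooth $\cL$-valued $(0,1)$-form. We diagonalize the real quadratic form
\[
J(X,\beta)=2\|\beta-\db X\|^2-\|\beta\|^2
\]
in two ways. Completing the square in $\beta$ and using Lemma \ref{lem:EM}, we get
\begin{equation}\label{J1}
J(X,\beta)=\|\beta-2\pr\db X\|^2+\tfrac12\,Q(X\cdot N).
\end{equation}

Now write $\beta=\mu\nu$ with a scalar form $\mu$, and define $\ell_\beta\in E^*$ by $\ell_\beta(\varphi)=\int\varphi\mu$. The integrand is smooth, since $z^2\mu$ is smooth near the poles of $z$. By Serre duality, the map $\beta\mapsto\ell_\beta$ is onto $E^*$, and its kernel consists of the forms $\db\xi$ with $\xi$ a section of $\cL$.

Apply the Hodge decomposition to the three components of $\beta$:
\[
\beta=\db Y+\bar\eta,\qquad Y=X_1+iX_2.
\]
Here $X_1,X_2$ are $\R^3$-valued with zero mean, and they depend $\R$-linearly on $\beta$. The coefficient of $\bar\omega_j$ in $\bar\eta_m$ is $\int\omega_j\beta_m=\ell_\beta(\nu_m\omega_j)$, $m=1,2,3$. Hence
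\[
\|\eta\|^2=H(\ell_\beta).
\]
By \eqref{beurling} and \eqref{nunu},
\[
\int\partial Y\cdot\beta=\iint\big(z(P)-z(P')\big)^2S(P,P')\mu(P)\mu(P')=Z(\ell_\beta).
\]
On the other hand, $\int\partial Y\cdot\bar\eta=0$ and $Y_t\cdot Y_{\bar t}=\frac14(Y_x\cdot Y_x+Y_y\cdot Y_y)$. Thus
\[
\RE Z(\ell_\beta)=\|\db X_1\|^2-\|\db X_2\|^2.
\]
Stokes' theorem gives $\|\db(X'+iX'')\|^2=\|\db X'\|^2+\|\db X''\|^2$ for real $X',X''$, so
\begin{align*}
\|\beta\|^2&=\|\db X_1\|^2+\|\db X_2\|^2+\|\eta\|^2,\\
\|\beta-\db X\|^2&=\|\db(X-X_1)\|^2+\|\db X_2\|^2+\|\eta\|^2.
\end{align*}
Combining these identities, we obtain
\begin{equation}\label{J2}
J(X,\beta)=2\|\db(X-X_1)\|^2+q(\ell_\beta).
\end{equation}

The substitutions $(X,\beta)\mapsto(X,\beta-2\pr\db X)$ and $(X,\beta)\mapsto(X-X_1,\beta)$ are invertible. The maps $X\mapsto X\cdot N$ and $\beta\mapsto\ell_\beta$ are surjective. So \eqref{J1} shows that $J$ has the same index as $Q$, and \eqref{J2} shows that it has the same index as $q$.

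Let $\mathcal R$ be the kernel of the bilinear form associated with $J$. By \eqref{J1}, the map $(X,\beta)\mapsto X\cdot N$ sends $\mathcal R$ onto the kernel of $Q$, and its kernel in $\mathcal R$ is
\[
\mathcal T=\{(\xi+\bar\xi,\,2\db\xi):\ \xi\text{ is a section of }\cL\}.
\]
By \eqref{J2}, the map $(X,\beta)\mapsto\ell_\beta$ sends $\mathcal R$ onto the kernel of $q$, and its kernel in $\mathcal R$ is $\mathcal T+(\R^3\times\{0\})$. This sum is direct, because no nonzero constant vector is everywhere orthogonal to $N$. Therefore $\Nul\Pi=\dim\mathcal R/\mathcal T=3+\nul q$. \qed

\subsection{Proof of Corollary \ref{cor}}
(a) We recall the standard argument; see \cite[Proposition 3.3]{CKM}. By Hersch's lemma \cite{H}, we may compose $\Pi$ with a M\"obius transformation so that $N$ has zero $g$-mean. Then $\lambda_1\area\le\int|\nabla N|^2=8\pi d$. If equality holds, the components of $N$ are first eigenfunctions, and $-\Delta_{g_*}N=\lambda_1\rho N$. Since also $-\Delta_{g_*}N=|\nabla N|_{g_*}^2N$, we get $g=(2/\lambda_1)g_\Pi$. Thus $\lambda_1(g_\Pi)=2$, that is, $\Ind\Pi=1$. Conversely, $\Ind\Pi=1$ gives $\lambda_1(g_\Pi)\area(g_\Pi)=2\cdot4\pi d$. It remains to apply Theorem \ref{thm:index}.

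(b) We have $q(\ell)+q(i\ell)=2H(\ell)\ge0$. So a real subspace $V$ on which $q$ is negative definite satisfies $V\cap iV=0$, and $\dim_\R V\le\dim_\C E$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
\subsection{Even and odd parts}\label{sec:evenodd}
For the moment let $f$ have simple roots and degree $2\gamma+1$ or $2\gamma+2$, with any $\gamma\ge0$, and let $\Pi(z,w)=z$ on $M_f$. The involution $T(z,w)=(z,-w)$ splits $E$ into
\[
E^+=\C\,dz,\qquad E^-=\{p(z)\,dz/w:\ \deg p\le\gamma+1\}.
\]
Indeed, these forms lie in $E$, and $\dim E=\gamma+3$. The tensor $Z$ is symmetric and invariant under $T\times T$. It equals $dz^2/\pi$ on the diagonal and vanishes at the points $(P,TP)$. Writing $P=(z,w)$ and $P'=(\zeta,w')$, we conclude that
\begin{equation}\label{Zhyp}
Z=\frac1{2\pi}\Big(1+\frac{F(z,\zeta)}{ww'}\Big)dz\,d\zeta,
\end{equation}
where $F$ is a symmetric polynomial of degree at most $\gamma+1$ in each variable, and $F(z,z)=f(z)$. Apply \eqref{Sorth} to $\omega=z^kdz/w$ and sum over the two sheets. The first term of \eqref{Zhyp} cancels, and for $\gamma=2$ the second gives \eqref{defF}. This proves the existence of the polynomial $F$ of Section \ref{sec:covers}.

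The forms $z^k\omega_j$ are odd. Hence $q=q^+\oplus q^-$, where
\[
q^+(\ell)=-\tfrac1{2\pi}\RE\big(\ell(dz)^2\big)
\]
has index one and nullity zero. The even functions on $M_f$ give the spectrum of the round sphere, so they contribute $1$ to $\Ind\Pi$ and $3$ to $\Nul\Pi$. Theorem \ref{thm:index} now yields

\begin{prop}\label{prop:odd}
The Laplacian on $T$-odd functions has exactly $\ind q^-$ eigenvalues below $2$, and it has the eigenvalue $2$ with multiplicity $\nul q^-$.
\end{prop}

\subsection{Final step of the proof}
Let $\gamma=2$. The forms $p_j\,dz/(\sqrt{2\pi}\,w)$, $j=0,1$, are orthonormal. In the coordinates $\ell_j=\ell(z^jdz/w)$, formulae \eqref{defA} and \eqref{Zhyp} give
\[
2\pi q^-(\ell)=\sum A_{jk}\ell_j\bar\ell_k-\RE\sum F_{jk}\ell_j\ell_k=|v|^2-\RE\big(v^{t}A^{-1/2}F\bar A^{-1/2}v\big),
\]
where $v=\bar A^{1/2}\ell$. The matrix $A^{-1/2}F\bar A^{-1/2}$ is symmetric. Let $\sigma_1,\dots,\sigma_4$ be its singular values. By Takagi's factorization, a unitary change of $v$ brings the form to $\sum_j\big(|v_j|^2-\sigma_j\RE v_j^2\big)$, whose eigenvalues are $1\pm\sigma_j$. With Proposition \ref{prop:odd}, this proves the second part of the theorem. In particular, $\Ind\Pi=1$ if and only if $\sigma(f)\le1$. Every Riemann surface of genus two is hyperelliptic, so the first part follows from Corollary \ref{cor}(a). \qed

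\subsection{The Bolza surface}
Put $\kappa(x)=\Gamma(x)/\Gamma(1-x)$. We use the classical complex beta integral
\begin{equation}\label{beta}
\frac1\pi\int_\C|t|^{2m-2}|1-t|^{2n-2}dx\,dy=\kappa(m)\kappa(n)\kappa(1-m-n),
\end{equation}
valid for $m,n>0$ with $m+n<1$.

Let $f=z^5-z$. Since $f(iz)=if(z)$, uniqueness of $F$ gives $F(iz,i\zeta)=iF(z,\zeta)$. Hence $F=\frac12(z^3\zeta^2+z^2\zeta^3-z-\zeta)$. The substitutions $z\mapsto iz$ and $z\mapsto1/z$ show that $1$ and $z$ are orthogonal and have the same squared norm $G$. Substituting $t=z^4$ and using \eqref{beta}, we find $G=\frac14\kappa(\frac18)\kappa(\frac38)$. So $A=G^{-1}\diag(1,3,3,1)$, and all four singular values equal $G/(2\sqrt3)$. This is \eqref{bolza}.

\subsection{Compactness of $\cM$}
Let $\lodd$ be the lowest odd eigenvalue of a double cover. It is a continuous function on $\cC$, because nearby branch sets are related by diffeomorphisms of $\SSS^2$ that are $C^1$-close to the identity. We have shown that $\lodd-2$ has the same sign as $1-\sigma$. Thus $\cM$ is closed, and the set $\{\sigma<1\}$ is open.

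We claim that $\lodd<2$ for a cover with two or four branch points. Otherwise $q^-\ge0$. Write $\omega_j=r_j(z)\,dz/w$, and test $q^-$ on complex multiples of the functional which evaluates $p$ at a point. This gives
\[
\sum_{j=1}^\gamma\frac{|r_j(z)|^2}{|f(z)|}\ge\frac1{2\pi(1+|z|^2)^2}.
\]
For $\gamma=0$ this is absurd. For $\gamma=1$ both sides have integral $1/2$ over $\C$, so they coincide. But the left side is unbounded, and the claim follows. The trivial two-sheeted cover has $\lodd=0$.

Now suppose that a sequence in $\cM$ converges to a six-tuple in which some points coincide. The limit points of odd multiplicity number $0$, $2$ or $4$. On the double cover branched over them there is a smooth odd function $u$ with $Q(u)<0$. Using a logarithmic cut-off, we may assume that $u$ vanishes over small discs around all the limit points. Outside these discs, the covers in our sequence eventually have the same monodromy as the limiting cover. So $u$ can be transplanted to them, giving $\lodd<2$. This contradiction proves Theorem \ref{thm:geom}(i). \qed

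\section{Prisms and antiprisms}\label{sec:prisms}
\subsection{Reduction to one function}
In this section $f=z^6+cz^3+1$, where $c\ne\pm2$. The substitutions $z\mapsto e^{2\pi i/3}z$ and $z\mapsto1/z$ show that $1$ and $z$ are orthogonal, with the same squared norm
\begin{equation}\label{Gdef}
G=G(c)=\frac1\pi\int_\C\frac{dx\,dy}{|f|}=\frac1\pi\int_{|z|<1}\frac{1+|z|^2}{|f|}\,dx\,dy.
\end{equation}
Thus $A=G^{-1}\diag(1,3,3,1)$. By the rotational symmetry, $F_{jk}=0$ unless $3$ divides $j+k$. Hence, for some $\alpha\in\C$,
\[
F=1+z^3\zeta^3+\alpha(z^3+\zeta^3)+(c/2-\alpha)(z^2\zeta+z\zeta^2).
\]
Put $U=\alpha G$ and $W=(c/2-\alpha)G/3$. The matrix $A^{-1/2}F\bar A^{-1/2}$ splits into an outer block, with indices $0,3$, and an inner block, with indices $1,2$. Their singular values are $|G\pm U|$ and $|W|,|W|$, respectively. So
\begin{equation}\label{sigmac}
\sigma(f)=\max\{|G+U|,\,|G-U|,\,|W|\}.
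\end{equation}

\begin{lemma}\label{lem:PF}
We have $W=-\frac12(c^2-4)\,\partial_cG$, where $\partial_c$ is the holomorphic derivative. The periods of $\omega=z\,dz/w$ satisfy
\begin{equation}\label{legendre}
\big((c^2-4)y'\big)'+\tfrac29\,y=0.
\end{equation}
\end{lemma}
\begin{proof}
The form $\eta=z^{-2}dz/w$ has no residues. Differentiation at fixed $z$ gives
\begin{align*}
3(c^2-4)\,\partial_c\omega&=-2\eta-c\,\omega-d\big((2z^{-1}+cz^2)/w\big),\\
3(c^2-4)\,\partial_c\eta&=c\,\eta+2\omega+d\big((cz^{-1}+2z^2)/w\big).
\end{align*}
Eliminating the periods of $\eta$, we obtain \eqref{legendre}.

For a meromorphic form $\varphi$ without residues, let $(\varphi,\omega)$ be $i/2$ times the cup product of the classes of $\varphi$ and $\bar\omega$. By Riemann's bilinear relations, this is a Hermitian expression in the periods with constant coefficients. It equals $\pv\int\varphi\bar\omega$: subtract from $\varphi$ the differentials of cut-off local primitives at the poles, and apply Stokes' theorem.

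We have $(\omega,\omega)=2\pi G$. The periods are holomorphic in $c$, so $(\partial_c\omega,\omega)=2\pi\,\partial_cG$. Condition \eqref{defF} with $\zeta=0$, $k=1$ says that $(\eta+\alpha\omega,\omega)=0$. Pairing the first identity above with $\omega$ now gives $3(c^2-4)\,\partial_cG=(2\alpha-c)G=-6W$.
\end{proof}

\subsection{Hypergeometric series}
For $|c|>2$, equation \eqref{legendre} has the solutions $y_1=c^{-1/3}h_1$ and $y_2=c^{-2/3}h_2$, where
\begin{align*}
h_1&={}_2F_1\big(\tfrac16,\tfrac23;\tfrac56;4c^{-2}\big)=\sum_{n\ge0}a_nc^{-2n},\\
h_2&={}_2F_1\big(\tfrac13,\tfrac56;\tfrac76;4c^{-2}\big)=\sum_{n\ge0}b_nc^{-2n}.
\end{align*}
The next formula is a factorization of the kind found by Dotsenko and Fateev \cite{DF}. We include a proof.

\begin{lemma}\label{lem:G}
For $|c|>2$ we have $G=a|y_1|^2-b|y_2|^2$, where
\[
a=\tfrac13\,2^{1/3}\kappa(\tfrac13)^3=3.25192\ldots,\qquad b=4/a=1.23003\ldots
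\]
\end{lemma}
\begin{proof}
Being a Hermitian form in the periods of $\omega$, the function $G$ is a Hermitian form in $y_1,y_2$ with constant coefficients. It is single-valued, whereas $y_1\bar y_2$ is multiplied by $e^{2\pi i/3}$ around infinity. So $G=a|y_1|^2-b|y_2|^2$ for some real $a,b$.

Write $f=(1-z^3/t_0)(1-t_0z^3)$ with $|t_0|<1$. As $c\to\infty$, we have $t_0\sim-1/c$, and the second factor tends to $1$ uniformly in the unit disc. Rescale $z$ by $t_0^{1/3}$ in the last integral in \eqref{Gdef}. Dominated convergence and \eqref{beta} give
\[
a=\lim_{c\to\infty}|c|^{2/3}G=\frac1\pi\int_\C\frac{dx\,dy}{|1-z^3|}=\tfrac13\kappa(\tfrac13)\kappa(\tfrac16).
\]
The duplication formula gives $\kappa(\frac16)=2^{1/3}\kappa(\frac13)^2$, and hence the stated value of $a$.

As $c\downarrow2$, the roots of $f$ collide in pairs, and \eqref{Gdef} gives $G=O(|\log(c-2)|)$. By the logarithmic asymptotics of ${}_2F_1(m,n;m+n;\cdot)$ at $1$, we have $y_j\sim C_j|\log(c-2)|$, where
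\[
C_1=\frac{2^{-1/3}\,\Gamma(5/6)}{\Gamma(1/6)\Gamma(2/3)},\qquad C_2=\frac{2^{-2/3}\,\Gamma(7/6)}{\Gamma(1/3)\Gamma(5/6)}.
\]
The terms of order $\log^2(c-2)$ must cancel, so $aC_1^2=bC_2^2$. Finally,
\[
C_1/C_2=6\cdot2^{1/3}\kappa(\tfrac13)/\kappa(\tfrac16)^2=2/a.\qedhere
\]
\end{proof}

Integrating \eqref{legendre} term by term, we find
\[
-(c^2-4)y_1'=\tfrac13c^{2/3}k_1,\qquad-(c^2-4)y_2'=\tfrac23c^{1/3}k_2,
\]
where $k_1=\sum a_nc^{-2n}/(1-3n)$ and $k_2=\sum b_nc^{-2n}/(1-6n)$. Put $s=|c|^{1/3}$. Lemmas \ref{lem:PF} and \ref{lem:G}, together with $U=cG/2-3W$, give
\begin{equation}\label{GUW}
\begin{aligned}
G&=as^{-2}|h_1|^2-bs^{-4}|h_2|^2,\\
W&=\tfrac c6\big(as^{-2}k_1\bar h_1-2bs^{-4}k_2\bar h_2\big),\\
U&=\tfrac c2\big(as^{-2}(h_1-k_1)\bar h_1+bs^{-4}(2k_2-h_2)\bar h_2\big).
\end{aligned}
\end{equation}

\subsection{Proof of Theorem \ref{thm:geom}(ii)}\label{sec:est}
Let $|c|\ge7$ and $\varepsilon=s^{-6}\le1/49$. We have $a_1=8/15$ and $b_1=20/21$. The coefficients $a_n,b_n$ are positive, and the ratios of consecutive ones are less than $4$. Summing geometric series, we get
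\[
|h_1-1|\le0.6\varepsilon,\quad|h_2-1|\le1.05\varepsilon,\quad|k_1-1|\le0.3\varepsilon,\quad|k_2-1|\le0.21\varepsilon.
\]
It follows that
\begin{align*}
\big||h_1|^2-1\big|&\le1.21\varepsilon,&\big||h_2|^2-1\big|&\le2.13\varepsilon,\\
|k_1\bar h_1-1|&\le0.91\varepsilon,&|k_2\bar h_2-1|&\le1.27\varepsilon,\\
|(h_1-k_1)\bar h_1|&\le0.92\varepsilon,&|(2k_2-h_2)\bar h_2-1|&\le2.56\varepsilon.
\end{align*}
Insert these bounds in \eqref{GUW}, and use $a<3.252$ and $bs^{-2}<0.337$:
\begin{gather*}
G\le as^{-2}-bs^{-4}+4.7s^{-8},\qquad|U|\le\tfrac12bs^{-1}+2s^{-5},\\
\Big||W|-\tfrac16(as-2bs^{-1})\Big|\le0.64s^{-5}.
\end{gather*}
For $s^3\ge7$, the upper bounds for $G$ and $|U|$ decrease with $s$, and the upper bound for $|W|$ increases. Evaluating at $|c|=7$, $10$ and $11$, we obtain
\begin{equation}\label{table}
\begin{array}{ll}
G\le0.824,\quad|U|\le0.400&\text{for }|c|\ge7,\\
G\le0.654,\quad|U|\le0.329&\text{for }|c|=10,\\
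|W|\le0.992&\text{for }7\le|c|\le10,\\
|W|\ge1.009&\text{for }|c|=11.
\end{array}
\end{equation}

If $|c|=10$, then $G+|U|\le0.983$, and \eqref{sigmac} gives $\sigma<1$. If $c$ is purely imaginary, then $h_j$ and $k_j$ are real, so $U$ is purely imaginary. Hence
\begin{equation}\label{outer}
|G\pm U|^2=G^2+|U|^2<0.84\qquad(c\in i\R,\ |c|\ge7),
\end{equation}
and $\sigma<1$ when in addition $|c|\le10$. Since $\{\sigma<1\}$ is open, all these branch sets lie in the interior of $\cM$.

For $|c|>2$ the roots of $f$ form two equilateral triangles centred at $0$, one on each side of the unit circle. For real $c$ the triangles are aligned and span a prism. For imaginary $c$ they are staggered. When $c=\pm5\sqrt2\,i$ they lie at heights $\pm1/\sqrt3$ on the sphere, and so span a regular octahedron. \qed

\subsection{Proof of Theorem \ref{thm:geom}(iii)}
Take a regular octahedron as base point, and let $\mathcal H$ be the image of $\pi_1(\cM_0)$ in $\pi_1(\cC)$. Since $\cM_0$ is invariant under $SO(3)$, the group $\mathcal H$ contains the braids traced by the rotations of the sphere that preserve the octahedron.

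Move $c$ along the imaginary axis from $5\sqrt2\,i$ to $10i$, along a semicircle to $-10i$, and along the axis to $-5\sqrt2\,i$. By part (ii), this path stays in $\cM_0$. The two triangles turn through $\pi/3$ in opposite directions. Follow this by a rotation of the whole sphere through $\pi/3$ which returns one triangle to its place. The resulting loop is homotopic in $\cC$ to the rotation of one face through $2\pi/3$, the other three vertices being fixed. Conjugating by rotations, we see that $\mathcal H$ contains such a braid for every face.

For an edge $e$ of the octahedron, let $\tau_e$ be the positive half twist along $e$. These twists generate $\pi_1(\cC)$, since some five edges form a path through all the vertices. The rotation of a face with sides $e_1,e_2,e_3$ is
\[
\tau_{e_1}\tau_{e_2}=\tau_{e_2}\tau_{e_3}=\tau_{e_3}\tau_{e_1},
\]
where the cyclic order of the sides is determined by the orientation of the sphere (see \cite{Ser}).

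Write $e\sim e'$ if both $\tau_e\tau_{e'}^{-1}$ and $\tau_e^{-1}\tau_{e'}$ lie in $\mathcal H$. This is an equivalence relation. Let $R,R'$ be the rotations of two adjacent faces. The twist along the common edge cancels in $R^{-1}R'$ and in $RR'^{-1}$, and twists along disjoint edges commute. So opposite sides of the quadrilateral formed by the two faces are equivalent. In other words, $e\sim e'$ whenever $e$ and $e'$ are disjoint and not parallel.

Label the vertices $\pm1,\pm2,\pm3$, with $j$ antipodal to $-j$. Then $\{1,2\}\sim\{-1,3\}\sim\{-3,2\}$. By symmetry, any two sides of a face are equivalent, and therefore all edges are equivalent. As $\mathcal H$ also contains $\tau_{e_1}\tau_{e_2}$, it contains every word of even length in the $\tau_e^{\pm1}$. A quarter turn of the sphere lies in $\mathcal H$ and induces an odd permutation of the vertices, so it is a word of odd length. Thus $\mathcal H=\pi_1(\cC)$.

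It follows that the preimage of $\cM_0$ in the universal cover of $\cC$ is path connected. That cover maps onto the Teichm\"uller space of the sphere with six marked points, which is the Teichm\"uller space of genus two. The image of the preimage of $\cM_0$ contains every marked Bolza surface. \qed

\subsection{Proof of Theorem \ref{thm:geom}(iv)}
On the same surface $M_f$ consider the map $\Pi_m=mz$, where $m>0$. Replacing $z$ by $mz$ does not change $E$. After division by $m^2$, it leaves $F$ unchanged in the form $q^-$ and replaces $A$ by
\[
G^{-1}\diag\big(m^{-2},\,2+m^{-2},\,2+m^2,\,m^2\big).
\]
The norm of the outer block depends continuously on $(c,m)$. The norm of the inner block becomes
\[
\frac{3|W|}{\sqrt{5+2m^2+2m^{-2}}},
\]
which is smaller than $|W|$ for $m\ne1$, provided $W\neq0$.

By \eqref{table}, there is $r_*\in(10,11)$ such that $|W(ir_*)|=1$ and $|W(ir)|>1$ for $r_*<r\le11$. By \eqref{outer}, we can fix $m\ne1$ close to $1$ so that both blocks have norm less than one at $c=ir_*$. The same is then true at $c=ir$ for all $r$ slightly larger than $r_*$. For such $r$, the metric $g_{\Pi_m}$ is maximal, while $g_f$ is not.

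By Corollary \ref{cor}(a), any maximal conformal metric on $M_f$ is a multiple of the pullback of a round metric on the $z$-sphere. Suppose that it is invariant under all automorphisms of $M_f$. Then this round metric is invariant under $z\mapsto e^{2\pi i/3}z$ and $z\mapsto1/z$, so it is the standard one. Our metric is then a multiple of $g_f$, which is not maximal. This contradiction completes the proof of Theorem \ref{thm:geom}. \qed

\end{document}
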